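\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Esq}{E_{\mathrm{sq}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{\ket{#1}\bra{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{There is a state whose squashed entanglement is not attained on any Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

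\begin{document}
\maketitle

\begin{abstract}
Squashed entanglement is an infimum over extensions of a bipartite state. It was recently shown that a finite dimensional extension need not attain it. We give an explicit state on $\C^9\otimes\C^9$ for which no extension attains it, even an infinite dimensional one. We also show that squashed entanglement in this dimension is not definable in any o-minimal structure, so it has no formula as an entropic optimization over systems of bounded size. As a corollary of the construction, it is undecidable whether a semialgebraic set of states, in a certain fixed dimension $d\times d$, contains a state of squashed entanglement at most $\frac12\log d$. The proofs turn nearly optimal extensions into traces on a crossed product of a rotation algebra.
\end{abstract}

\section{Introduction}

The squashed entanglement of a state $\rho$ on a finite dimensional space $A\otimes B$ is
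\[
\Esq(\rho)=\frac12\inf I(A:B|E),
\]
where the infimum is over all states on $A\otimes B\otimes E$ with marginal $\rho$. It was introduced by Christandl and Winter \cite{CW04}. It is one of the best behaved entanglement measures, being additive \cite{CW04}, continuous \cite{AF04}, monogamous \cite{KW04} and faithful \cite{BCY11}. Its drawback, visible from the start \cite[Remark 8]{CW04}, is that the size of $E$ is unrestricted. So it is not clear that an optimal extension exists, or that $\Esq$ can be found by a finite optimization. See \cite{BG14,WCDHW26} for the general problem of bounding quantum auxiliary systems.

Recently Ahmed and Smith \cite{AS26} showed that a partially dephased Bell pair has no optimal \emph{finite dimensional} extension, by improving any given extension to a larger one. This leaves two problems open. First, allowing infinite dimensional $E$ does not change the infimum \cite[Lemma 4]{Shi16}, and it might turn the infimum into a minimum. Second, $\Esq$ might be given by some other finite formula, even though its defining one cannot be truncated. We answer both in the negative.

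Call an extension \textbf{optimal} if it attains the infimum, and let $\T$ be the unit circle.

\begin{theorem}\label{thm:attain}
There is an explicit family $(\rho_z)_{z\in\T}$ of states on $\C^9\otimes\C^9$ with $\Esq(\rho_z)=\log 3$ for all $z$, such that:
\begin{enumerate}
\item If $z$ is not a root of unity, for example $z=(3+4\sqrt{-1})/5$, then $\rho_z$ has no optimal extension on any Hilbert space $E$, of finite or infinite dimension.
\item If $z^3$ has finite order $q$, then $\rho_z$ has an optimal extension, and the least possible $\dim E$ lies between $q$ and $9q$.
\end{enumerate}
\end{theorem}

For the second problem we need to say what a finite formula is. An expansion of the real field is \textbf{o-minimal} if each definable subset of $\R$ is a finite union of points and intervals. The real field with the exponential function is o-minimal \cite{Wil96}, and it stays so after adding all restricted analytic functions \cite{DM94}. In a fixed dimension, entropies, R\'enyi divergences, fidelities and Schatten norms are definable there. So is anything built from them by arithmetic and finitely many infima and suprema over states, measurements and channels of bounded dimension. The next theorem rules out all such formulas.

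\begin{theorem}\label{thm:formula}
The function $\Esq$ on the states of $\C^9\otimes\C^9$ is not definable in any o-minimal expansion of the real field.
\end{theorem}

In fact one level set of $\Esq$ already encodes the integers, and this gives:

\begin{theorem}\label{thm:undec}
There is an integer $d$ for which the following problem is undecidable. Given a set of states on $\C^d\otimes\C^d$, described by a Boolean combination of polynomial inequalities with integer coefficients, decide whether it contains a state with $\Esq(\rho)\le\frac12\log d$.
\end{theorem}

Computing $\Esq$ was known to be NP-hard when the dimension grows \cite{Hua14}. Note that Theorem \ref{thm:undec} is about exact comparison over a family of states. It does not settle whether $\Esq$ of a single state can be approximated by an algorithm \cite{FF22}.

\subsection{From extensions to traces}

Let $\cA_z$ be the universal $C^*$-algebra generated by unitaries $u_0,u_1,u_2$ with
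\begin{equation}\label{eq:rel}
u_0^3=u_1^3=u_2^3=1,\qquad u_0u_1u_2=z .
\end{equation}
We will define a convex set $\cS_z$ of states, all of which have $\Esq\ge\log3$. This bound comes from an entropic uncertainty relation, as it does for the flower states of \cite{CW05}. The main work is to understand when it is tight.

A finite dimensional representation of $\cA_z$ gives a state in $\cS_z$ and an extension meeting the bound. Conversely, a sequence of extensions approaching the bound gives a trace on $\cA_z$. An extension meeting it exactly gives a finite dimensional representation, even when $E$ is infinite dimensional. Taking determinants in \eqref{eq:rel} then forces $z$ to be a root of unity.

The plan of forcing relations that have approximate but no exact matrix solutions comes from the proofs that quantum correlation sets are not closed \cite{Slo19,DPP19,MR20}. In those proofs one may prescribe the measurement statistics of the unknown system. Here we only control the marginal on $AB$ and one entropic quantity, so the measurements themselves have to be extracted from an entropy inequality.

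\subsection{Finding the integers}

The states in $\cS_z$ have a matrix coefficient which records the trace of $u_0$. When $z^3$ has order $q$, the largest modulus of this trace lies between $1/q$ and $\sqrt3/q$. When $z$ is not a root of unity it is $0$. Comparing the coefficient with $|z-1|$ therefore singles out the points $z=e^{2\pi\sqrt{-1}/(3n)}$. This infinite discrete set proves Theorem \ref{thm:formula}. Theorem \ref{thm:undec} follows by a reduction from Hilbert's tenth problem, in the spirit of Hatami and Norin's use of a discrete set of extremal graph densities \cite{HN11}.

\section{The algebras $\cA_z$}

A trace on a $C^*$-algebra will mean a tracial state. We write $\Tr$ for the usual trace of an operator and $\tr$ for the normalized trace on matrices. The symbol $\propto$ means equality up to a scalar of modulus $1$. Throughout, $\omega=e^{2\pi\sqrt{-1}/3}$, and $q\in\{1,2,\dots,\infty\}$ is the order of $\lambda=z^3$.

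The following change of generators exhibits $\cA_z$ as a rotation algebra crossed by an automorphism of order three. Such crossed products are well studied \cite{ELPW10}, and we prove the few facts we need.

\begin{lemma}\label{lem:weyl}
Let $a,U$ be unitaries with $a^3=1$. Put $V=aUa^*$ and $W=aVa^*$. Then
\[
u_0=a,\qquad u_1=aU,\qquad u_2=z(u_0u_1)^*
\]
satisfy \eqref{eq:rel} if and only if $UVW=1$ and $VU=\lambda UV$.
\end{lemma}
\begin{proof}
We have $u_1^3=(aU)^3=VWU$ and $(u_0u_1)^3=(a^2U)^3=WVU$. So $u_1^3=1$ if and only if $UVW=1$, and $u_2^3=1$ if and only if $WVU=\lambda$. When $W=(UV)^*$, the latter says $VU=\lambda UV$.
\end{proof}

Every solution of \eqref{eq:rel} has this form, with $a=u_0$ and $U=u_0^*u_1$. For $v=(m,n)\in\Z^2$ write $T_v=U^mV^n$, so that $T_vT_w\propto T_{v+w}$.

\subsection{Traces}

\begin{proposition}\label{prop:trace}
Let $\tau$ be a trace on $\cA_z$. Then $|\tau(u_0)|\le\sqrt3/q$, where the right side is $0$ if $q=\infty$. If $q>1$, then $\tau(U)=\tau(V)=\tau(W)=0$.
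\end{proposition}
\begin{proof}
Congruence modulo $q=\infty$ will mean equality. If $v\not\equiv0\pmod q$, then conjugation by $U$ or by $V$ multiplies $T_v$ by a scalar other than $1$. Hence $\tau(T_v)=0$. This proves the second claim. It also shows that the $T_v$, for pairwise incongruent $v$, are orthonormal in $L^2(\cA_z,\tau)$.

Now $aT_va^*\propto T_{Rv}$, where $R(m,n)=(-n,m-n)$. So $T_vaT_v^*\propto T_{v-Rv}\,a$, and
\[
|\tau(T_wa)|=|\tau(a)|\qquad\text{for all }w\in(1-R)\Z^2 .
\]
Since $\det(1-R)=3$, this lattice meets at least $q^2/3$ classes modulo $q$. Bessel's inequality for the unit vector $a$ gives the bound.
\end{proof}

\subsection{Finite dimensional representations}

\begin{proposition}\label{prop:reps}
If $\cA_z$ has a unital representation of finite dimension $n\geq 1$, then $q$ is finite and divides $n$. If $q$ is finite, then there is a representation of dimension $q$ with $|\tr u_0|\ge1/q$.
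\end{proposition}
\begin{proof}
Taking determinants in \eqref{eq:rel} and cubing gives $\lambda^n=1$.

Let $q$ be finite, and let $U,V_0\in M_q(\C)$ be the clock and shift matrices, with $V_0U=\lambda UV_0$. Recall that they generate $M_q(\C)$, and that any pair of unitaries in $M_q(\C)$ with this relation is conjugate to them up to phases. The pair $(V_0,(UV_0)^*)$ has the same relation. So there is a unitary $a$ with
\begin{equation}\label{eq:cliff}
aUa^*\propto V_0,\qquad aV_0a^*\propto(UV_0)^* .
\end{equation}
The $q^2$ matrices $U^mV_0^n$, $0\le m,n<q$, are an orthonormal basis for $\tr$. Hence one of them has $|\tr(U^mV_0^na)|\ge1/q$. Replacing $a$ by $U^mV_0^na$ preserves \eqref{eq:cliff}, so we may assume $|\tr a|\ge1/q$.

Put $V=aUa^*$ and $W=aVa^*$. Then $VU=\lambda UV$, and $UVW$ is a scalar. Multiplying $U$ by a phase multiplies this scalar by the cube of that phase, so we may assume $UVW=1$. Conjugating this by $a$ and comparing with $VWU=1$ gives $aWa^*=U$. Thus $a^3$ commutes with $U$ and $V$, and is a scalar. Multiply $a$ by a phase to get $a^3=1$, and apply Lemma \ref{lem:weyl}.
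\end{proof}

\section{Squashed entanglement}

Logarithms are natural, and inner products are linear in the second variable. The systems $E$ and $F$ may be infinite dimensional. We may take them separable, since density operators have separable support. All other systems are finite dimensional. As in \cite{Shi16}, we define $I(A:E)$ as a relative entropy and put
\[
H(A|E)=H(A)-I(A:E),\qquad I(A:B|E)=H(A|E)-H(A|BE).
\]
For a pure state on $ABEF$ one has $I(A:BE)+I(A:F)=2H(A)$ \cite[Section 2]{Shi16}, and so
\begin{equation}\label{eq:dual}
I(A:B|E)=H(A|E)+H(A|F).
\end{equation}
We use the following standard facts.
\begin{itemize}
\item[(F1)] \emph{Continuity} \cite{AF04}. $H(A|E)$ is uniformly continuous in trace norm, with a modulus depending only on $\dim A$. In fixed dimension, $\Esq$ is continuous.
\item[(F2)] \emph{Uncertainty} \cite{BCCRR10}. Given a state on $\C^3\otimes E\otimes F$, let $Y$ and $K$ be the outcomes of measuring $\C^3$ in the standard basis and in the Fourier basis. Then $H(K|E)+H(Y|F)\ge\log3$.
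\item[(F3)] \emph{Guessing} \cite{KRS09,Tom16}. If $K$ is classical, the supremum over POVMs on $E$ of the probability of guessing $K$ is at least $e^{-H(K|E)}\ge1-H(K|E)$.
\end{itemize}
These are usually stated in finite dimensions, and they extend by \textbf{truncation}. Apply to $E$ and $F$ the channels which compress to the first $n$ basis vectors and send the remaining weight to the first one. The resulting states converge in trace norm. Their mutual informations converge as well, by data processing and lower semicontinuity.

\subsection{The states}

Indices $i,j,k$ run over $\Z/3\Z$. Put $z_0=z$ and $z_1=z_2=1$.

\begin{definition}\label{def:array}
A \textbf{$z$-array} is a family of nine unit vectors $\psi_{ij}$ in a Hilbert space with
\begin{equation}\label{eq:array}
\psi_{i,i-1}=z_i\,\psi_{i-1,i}\qquad\text{for all }i.
\end{equation}
Its row Fourier transform is $\varphi_{ik}=\frac13\sum_j\omega^{-jk}\psi_{ij}$. Let $A=B=\C^9$, with basis $\ket{ik}$. The \textbf{state of the array} is the marginal on $AB$ of the unit vector
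\begin{equation}\label{eq:pur}
\Psi=\frac1{\sqrt3}\sum_{i,k}\ket{ik}_A\ket{ik}_B\otimes\varphi_{ik}.
\end{equation}
We write $\cS_z$ for the set of states of $z$-arrays.
\end{definition}

So a $z$-array is a $3\times3$ matrix of unit vectors which is symmetric up to one phase. Note that $\psi_{ij}=\sum_k\omega^{jk}\varphi_{ik}$ and $\sum_k\|\varphi_{ik}\|^2=1$. Writing $x,x'$ for pairs $ik$, the state of the array is the maximally correlated state
\[
\rho=\frac13\sum_{x,x'}\langle\varphi_{x'},\varphi_x\rangle\,\ket{xx}\bra{x'x'} .
\]
Thus $\rho$ and the Gram matrix of the array determine each other linearly. In particular
\[
t(\rho):=\langle\psi_{00},\psi_{01}\rangle
\]
is a linear function of $\rho$.

\begin{example}\label{ex:rho}
Take the six vectors $\psi_{ii}$, $\psi_{i,i+1}$ to be orthonormal, and define the other three by \eqref{eq:array}. We denote the state of this array by $\rho_z$. It depends continuously on $z$.
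\end{example}

Let $\rho\in\cS_z$. Take any extension of $\rho$ by a system $E$, and purify it by a system $F$. Since $\rho$ is supported on the span of the $\ket{xx}$, the purification has the form \eqref{eq:pur} with $\varphi_{ik}\in E\otimes F$. Being a $z$-array is a property of the Gram matrix. So \emph{every extension of $\rho$ comes from a $z$-array in $E\otimes F$.}

Once $B$ is traced out, $A$ is a classical pair $(X,K)$, with the row $X$ uniform. By \eqref{eq:dual},
\begin{equation}\label{eq:cmi}
I(A:B|E)=H(X|E)+H(K|XE)+H(X|F)+H(K|XF).
\end{equation}
We also use the state $\frac19\sum_{i,j}\proj{ij}_{XY}\otimes\proj{\psi_{ij}}$, which has the same marginal on $XEF$.

\begin{proposition}\label{prop:lower}
Every extension of a state in $\cS_z$ satisfies
\[
I(A:B|E)\ge2\log3+I(X:Y|E)+I(X:Y|F).
\]
In particular $\Esq\ge\log3$ on $\cS_z$.
\end{proposition}
\begin{proof}
Let $e_k=\frac1{\sqrt3}\sum_j\omega^{jk}\ket j$. For each $i$,
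\[
\frac1{\sqrt3}\sum_j\ket j\otimes\psi_{ij}=\sum_ke_k\otimes\varphi_{ik}.
\]
Apply (F2) to this vector and average over $i$. This gives $H(K|XE)\ge\log3-H(Y|XF)$, and the same with $E$ and $F$ exchanged. Since $\psi_{ij}\propto\psi_{ji}$, we also have $H(X|E)=H(Y|E)$ and $H(X|F)=H(Y|F)$. Substitute these in \eqref{eq:cmi}. The last claim follows from strong subadditivity.
\end{proof}

We call $\delta=I(A:B|E)-2\log3$ the \textbf{excess} of the extension. Representations give extensions of excess zero:

\begin{proposition}\label{prop:complete}
A representation of $\cA_z$ of finite dimension $n$ gives a state $\rho\in\cS_z$ with $t(\rho)=\tr u_0$, together with an extension of excess $0$ with $\dim E=n$. If $q$ is finite, then $\rho_z$ arises in this way with $n\le9q$.
\end{proposition}
\begin{proof}
Identify $L^2(M_n(\C),\tr)$ with $E\otimes F=\C^n\otimes\C^n$. A matrix $x$ then has marginals $xx^*/n$ on $E$ and $(x^*x)^T/n$ on $F$. Put
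\[
\chi_0=1,\qquad\chi_1=u_1^*,\qquad\chi_2=\bar zu_0,\qquad\psi_{ij}=u_i^{\,j-i-1}\chi_i .
\]
By \eqref{eq:rel} we have $u_i\chi_i=z_i\chi_{i-1}$, which is \eqref{eq:array}. Also $\langle\psi_{00},\psi_{01}\rangle=\tr u_0$.

Let $P_{ik}$ be the spectral projection of $u_i$ for $\omega^k$. Then $\varphi_{ik}\propto P_{ik}\chi_i$, with marginals $P_{ik}/n$ and $(\chi_i^*P_{ik}\chi_i)^T/n$. For fixed $i$, on either side, these three operators have orthogonal supports and sum to $1/n$. So $H(X|E)=H(X|F)=\log3$ and $H(K|XE)=H(K|XF)=0$. By \eqref{eq:cmi} the excess is $0$.

To get $\rho_z$, we need the six vectors $\psi_{ii},\psi_{i,i+1}$ to be orthogonal. The map $u_i\mapsto\omega u_i$ preserves \eqref{eq:rel}, so it defines a $\Z/3\Z$-grading. Up to phases, the six vectors are
\[
1,\ u_2^*u_0\ \ (\text{degree }0),\qquad u_0,\ u_1\ \ (\text{degree }1),\qquad u_0^*,\ u_1^*\ \ (\text{degree }2).
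\]
Up to phases and complex conjugation, the inner products within the three pairs are the traces of $u_2^*u_0\propto W$, of $u_0^*u_1=U$ and of $u_1u_0^*=V$.

If $q>1$, take the representation $(u_i)$ from Proposition \ref{prop:reps} and form $(u_i\oplus\omega u_i\oplus\omega^2u_i)$. Its trace vanishes in nonzero degree, and it vanishes on $U,V,W$ by Proposition \ref{prop:trace}. If $q=1$, the sum of the nine characters $(u_0,u_1,u_2)=(\omega^l,\omega^m,z\omega^{-l-m})$ has the same two properties.
\end{proof}

\subsection{Rigidity}

We now prove the converse, in a form that allows errors.

\begin{theorem}\label{thm:rigid}
There is a function $\varepsilon$, with $\varepsilon(0)=0$ and $\varepsilon(\delta)\to0$ as $\delta\to0$, for which the following holds. Suppose $\rho\in\cS_z$ has an extension by $E$ of excess $\delta$. Then there are a density operator $\sigma$ and unitaries $u_0,u_1,u_2$ on $E$, with $u_i^3=1$, such that
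\[
\|u_i\sigma u_i^*-\sigma\|_1,\qquad\|(u_1u_2u_0-z)\sigma^{1/2}\|_2,\qquad|\Tr(\sigma u_0)-t(\rho)|
\]
are all at most $\varepsilon(\delta)$.
\end{theorem}

Here the norms are the unnormalized Schatten norms. Note that $u_1u_2u_0=z$ is equivalent to $u_0u_1u_2=z$.

The first step is to show that $E$ knows almost nothing about the row. Classically, if $X$ and $Y$ are independent and identically distributed given $E$, then any information that $E$ has about them makes the event $X=Y$ more likely. But our $X$ and $Y$ are independent. The next lemma is a quantum version of this observation.

\begin{lemma}\label{lem:exch}
Let $\sigma_{ij}=\sigma_{ji}$ be density operators on $E$. Put $\sigma_i=\frac13\sum_j\sigma_{ij}$ and $\bar\sigma=\frac13\sum_i\sigma_i$. In the state $\frac19\sum_{i,j}\proj{ij}_{XY}\otimes\sigma_{ij}$,
\[
I(X:Y|E)\ge2\Bigl(\frac19\sum_i\|\sigma_i-\bar\sigma\|_1^2\Bigr)^2 .
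\]
\end{lemma}
\begin{proof}
By truncation and continuity we may assume that $E$ is finite dimensional and all $\sigma_{ij}$ are invertible. On self-adjoint operators consider the Bogoliubov--Kubo--Mori inner product
\[
\gamma(x,y)=\int_0^\infty\Tr\bigl[x(\bar\sigma+s)^{-1}y(\bar\sigma+s)^{-1}\bigr]\,ds .
\]
It has $\gamma(\bar\sigma,x)=\Tr x$. Lieb's triple matrix inequality \cite[Theorem 7]{Lie73} says that
\[
\Tr\exp(\log\sigma_i+\log\sigma_j-\log\bar\sigma)\le\gamma(\sigma_i,\sigma_j).
\]
So $r_{ij}=\frac19\gamma(\sigma_i,\sigma_j)$ is a probability distribution. For a state $\xi$ and a self-adjoint $h$ one has $\Tr\xi(\log\xi-h)\ge-\log\Tr e^h$. Therefore
\begin{align*}
I(X:Y|E)&=\frac19\sum_{i,j}\Tr\sigma_{ij}\bigl(\log\sigma_{ij}-\log\sigma_i-\log\sigma_j+\log\bar\sigma\bigr)\\
&\ge\frac19\sum_{i,j}\log\frac{1/9}{r_{ij}}\ \ge\ 2\Bigl(\sum_ir_{ii}-\frac13\Bigr)^2 .
\end{align*}
The last step is Pinsker's inequality for the event $i=j$. Also
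\[
\sum_ir_{ii}-\frac13=\frac19\sum_i\gamma(\sigma_i-\bar\sigma,\sigma_i-\bar\sigma).
\]
It remains to see that $\gamma(x,x)\ge\|x\|_1^2$. In an eigenbasis of $\bar\sigma$, with eigenvalues $\mu_a$, we have $\gamma(x,x)=\sum_{a,b}|x_{ab}|^2/L(\mu_a,\mu_b)$. Here $L$ is the logarithmic mean, which is at most the arithmetic mean. With $w=\operatorname{sign}(x)$, Cauchy--Schwarz gives
\[
\|x\|_1^2=(\Tr wx)^2\le\gamma(x,x)\sum_{a,b}|w_{ab}|^2\,\frac{\mu_a+\mu_b}2=\gamma(x,x)\Tr(\bar\sigma w^2)\le\gamma(x,x).\qedhere
\]
\end{proof}

The second step finds projective measurements on $E$ itself.

\begin{lemma}\label{lem:pvm}
Let $\varphi_0,\varphi_1,\varphi_2\in E\otimes F$ with $\sum_k\|\varphi_k\|^2=1$, and consider the state $\sum_k\proj k_K\otimes\proj{\varphi_k}$. There are projections $P_0,P_1,P_2$ on $E$, with sum $1$, such that
\[
\sum_k\|(1-P_k)\varphi_k\|^2\le5H(K|E).
\]
\end{lemma}
\begin{proof}
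We apply the Helstrom test twice. Let $a_k=\Tr_F\proj{\varphi_k}$. Let $P_0$ be the support projection of the positive part of $a_0-a_1-a_2$, and put $Q=1-P_0$. Let $P_1\le Q$ be the support projection of the positive part of $Q(a_1-a_2)Q$, and put $P_2=Q-P_1$. Over operators $0\le T\le1$, the projections $P_0$ and $P_1$ respectively minimize
\begin{align*}
f_0(T)&=\Tr(1-T)a_0+\Tr T(a_1+a_2),\\
f_1(T)&=\|(1-T)^{1/2}Q\varphi_1\|^2+\|T^{1/2}Q\varphi_2\|^2 .
\end{align*}
The sum to be bounded equals $f_0(P_0)+f_1(P_1)$.

Let $(M_k)$ be a POVM which guesses $K$ with error probability $\eta$. Then $f_0(P_0)\le f_0(M_0)\le\eta$. Writing $Q\varphi_k=\varphi_k-P_0\varphi_k$, we get
\[
f_1(P_1)\le f_1(M_1)\le2\eta+2\bigl(\|P_0\varphi_1\|^2+\|P_0\varphi_2\|^2\bigr)\le4\eta .
\]
Take the infimum over $(M_k)$ and use (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Call a quantity \emph{small} if it is bounded by a universal function of $\delta$ which vanishes and is continuous at $0$. Write $\approx$ when the norm of the difference is small.

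Let $(\psi_{ij})$ be the array of the extension. By Proposition \ref{prop:lower}, $I(X:Y|E)$ and $I(X:Y|F)$ are at most $\delta$. By Lemma \ref{lem:exch} and (F1), $I(X:E)$ and $I(X:F)$ are small. Since $H(X)=\log3$, equation \eqref{eq:cmi} reads
\[
H(K|XE)+H(K|XF)=\delta+I(X:E)+I(X:F).
\]
So for each $i$ the nonnegative numbers $H(K|E,X=i)$ and $H(K|F,X=i)$ are small.

Apply Lemma \ref{lem:pvm} to row $i$ to get projections $P_{ik}$ on $E$, and put $u_i=\sum_k\omega^kP_{ik}$. Define unitaries $v_i$ on $F$ in the same way. Then $u_i^3=1$ and $u_i\varphi_{ik}\approx\omega^k\varphi_{ik}\approx v_i\varphi_{ik}$. Hence
\begin{equation}\label{eq:shift}
u_i\psi_{ij}\approx\psi_{i,j+1}\approx v_i\psi_{ij}.
\end{equation}
Put $\chi_i=\psi_{i,i+1}$ and $\sigma=\Tr_F\proj{\chi_0}$. By \eqref{eq:shift} and \eqref{eq:array},
\[
u_i\chi_i\approx z_i\chi_{i-1}\approx v_i\chi_i .
\]
Using this for $i=0,2,1$ in turn gives $u_1u_2u_0\chi_0\approx z\chi_0$, which is the second estimate. Also $u_0^*\chi_0\approx\psi_{00}$, so $\langle\chi_0,u_0\chi_0\rangle\approx t(\rho)$, which is the third.

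For the first estimate we move each $u_i$ over to $F$, as in the argument that synchronous correlations come from traces \cite{PSSTW16}. The unitaries $w_0=1$, $w_2=\bar zv_0$ and $w_1=\bar zv_2v_0$ act on $F$ and satisfy $w_i\chi_0\approx\chi_i$. So
\[
u_i\chi_0=w_i^*u_iw_i\chi_0\approx w_i^*u_i\chi_i\approx w_i^*v_i\chi_i\approx w_i^*v_iw_i\chi_0 .
\]
The vector on the left has marginal $u_i\sigma u_i^*$ on $E$. The vector on the right has marginal $\sigma$.
\end{proof}

This separates attaining the bound from approaching it:

\begin{corollary}\label{cor:sound}
Let $\rho\in\cS_z$.
\begin{enumerate}
\item If $\rho$ has an extension by $E$ of excess $0$, then $\cA_z$ has a unital representation on a nonzero finite dimensional subspace of $E$.
\item If $\Esq(\rho)=\log3$, then $\cA_z$ has a trace $\tau$ with $\tau(u_0)=t(\rho)$.
\end{enumerate}
\end{corollary}
\begin{proof}
1. By Theorem \ref{thm:rigid}, the $u_i$ commute with $\sigma$, and $u_1u_2u_0=z$ on the support of $\sigma$. Since $\sigma$ is a density operator, it has a positive eigenvalue with a finite dimensional eigenspace. Restrict the $u_i$ to that eigenspace.

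2. Take extensions with excess tending to $0$. By Theorem \ref{thm:rigid}, each gives a state $\Tr(\sigma\,\cdot)$ on the universal $C^*$-algebra of three unitaries with $u_i^3=1$. Let $\tau$ be a weak$^*$ cluster point of these states. It is invariant under conjugation by the generators, so it is a trace. It has $\tau(u_0)=t(\rho)$, and $\tau(x^*x)=0$ for $x=u_1u_2u_0-z$. Thus $\tau$ vanishes on the closed ideal generated by $x$, and descends to $\cA_z$.
\end{proof}

\subsection{Non-attainment and undecidability}

\begin{proof}[Proof of Theorem \ref{thm:attain}]
Take the states $\rho_z$ of Example \ref{ex:rho}. Suppose $z$ is a root of unity. By Propositions \ref{prop:lower} and \ref{prop:complete}, $\Esq(\rho_z)=\log3$, and there is an optimal extension with $\dim E\le9q$. Roots of unity are dense in $\T$ and $\Esq$ is continuous, so $\Esq(\rho_z)=\log3$ for every $z$.

An optimal extension of $\rho_z$ therefore has excess $0$. By Corollary \ref{cor:sound} and Proposition \ref{prop:reps}, it can exist only if $q$ is finite and $\dim E\ge q$.
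\end{proof}

For the other two theorems, parametrize an arc of $\T$ by
\[
z(y)=\frac{y+\sqrt{-1}}{y-\sqrt{-1}}=e^{\theta\sqrt{-1}},\qquad y=\cot(\theta/2)\ge2 .
\]
On this arc $0<\theta<1$. Let
\[
\cK=\Bigl\{(y,\rho):\ y\ge2,\quad\rho\in\cS_{z(y)},\quad|t(\rho)|\ge\tfrac9{20}|z(y)-1|\Bigr\}.
\]
This is a semialgebraic set defined over $\mathbb{Q}$, because arrays may be taken in $\C^9$ and $\omega$ is algebraic. Put $c_n=\cot\frac{\pi}{3n}$.

\begin{proposition}\label{prop:integers}
There is a $\rho$ with $(y,\rho)\in\cK$ and $\Esq(\rho)=\log3$ if and only if $y=c_n$ for some integer $n\ge3$.
\end{proposition}
\begin{proof}
Note that $c_2<2<c_3$. If $y=c_n$ with $n\ge3$, then $\theta=2\pi/(3n)$ and $q=n$. Propositions \ref{prop:reps} and \ref{prop:complete} give $\rho\in\cS_z$ with $\Esq(\rho)=\log3$ and
\[
|t(\rho)|\ge\frac1n=\frac{3\theta}{2\pi}\ge\frac9{20}|z-1| .
\]
Conversely, suppose such a $\rho$ exists. Then $t(\rho)\ne0$. By Corollary \ref{cor:sound} and Proposition \ref{prop:trace}, $q$ is finite and $|t(\rho)|\le\sqrt3/q$. Write $3\theta=2\pi p/q$ with $p$ a positive integer. Since $|z-1|=2\sin(\theta/2)\ge0.95\,\theta$, we get
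\[
0.4275\,\theta\le|t(\rho)|\le\frac{\sqrt3}q=\frac{3\sqrt3\,\theta}{2\pi p}<\frac{0.83\,\theta}p .
\]
So $p=1$ and $y=c_q$. Finally $y\ge2$ forces $q\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
By Proposition \ref{prop:integers}, any expansion of the real field which defines $\Esq$ on $\C^9\otimes\C^9$ also defines $\{c_n:n\ge3\}$. This set is infinite and contains no interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undec}]
There is a fixed $\ell$ for which it is undecidable whether a nonconstant $P\in\Z[x_1,\dots,x_\ell]$ has a zero in nonnegative integers \cite{Mat93}. We reduce from this problem, with $d=9^{\ell+2}$.

First we recover integers from the $c_n$. Let $g(s)=\cot\alpha$, where $\alpha=\pi/(3s)$ and $s\ge3$. Then $g'(s)=\frac3\pi(\alpha/\sin\alpha)^2$. Since $\sin\alpha\le\alpha\le\tan\alpha$, this lies between $\frac3\pi$ and $\frac3\pi(1+g(s)^{-2})$. So for integers $N\ge3$ and $m\ge0$,
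\begin{equation}\label{eq:spacing}
\frac{3m}\pi\le c_{N+m}-c_N\le\frac{3m}\pi\,(1+c_N^{-2}).
\end{equation}

Let $P$ have degree $D$, and let $C$ be the sum of the absolute values of its coefficients. For real variables $y,y',y_1,\dots,y_\ell$ put
\[
x_r=\frac{y_r-y}{y'-y},\qquad M=1+2\sum_rx_r,
\]
and consider the conditions
\begin{equation}\label{eq:system}
0<y'-y<\tfrac32,\qquad y_r\ge y\ \text{ for all }r,\qquad y^2>2CDM^D,\qquad|P(x)|<\tfrac12 .
\end{equation}
We claim that they have a solution in $\{c_n:n\ge3\}$ if and only if $P$ has a zero in nonnegative integers.

Let all the variables lie in this set, with $y=c_N$. By \eqref{eq:spacing}, the first two conditions say exactly that $y'=c_{N+1}$ and $y_r=c_{N+m_r}$ for integers $m_r\ge0$. In that case \eqref{eq:spacing} also gives
\[
x_r\le(1+y^{-2})\,m_r,\qquad m_r\le(1+y^{-2})\,x_r .
\]
Hence $x,m\in[0,M]^\ell$ and $|x_r-m_r|\le M/y^2$, so $|P(x)-P(m)|\le CDM^D/y^2$. Under the third condition, the fourth is therefore equivalent to $P(m)=0$. For fixed $m$ we have $x_r\le2m_r$, so the third condition holds for all large $N$. This proves the claim.

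Now let $\mathcal F_P$ be the set of states $\rho\otimes\rho'\otimes\rho^{(1)}\otimes\dots\otimes\rho^{(\ell)}$ on $\C^d\otimes\C^d$ such that $(y,\rho)$, $(y',\rho')$ and all $(y_r,\rho^{(r)})$ lie in $\cK$, for some real solution of \eqref{eq:system}. By Tarski's quantifier elimination, a description of $\mathcal F_P$ of the required form can be computed from $P$.

Squashed entanglement is additive on tensor products \cite{CW04}, and each factor has $\Esq\ge\log3$. So a member of $\mathcal F_P$ has $\Esq\le(\ell+2)\log3=\frac12\log d$ exactly when every factor has $\Esq=\log3$. By Proposition \ref{prop:integers} and the claim, such a member exists if and only if $P$ has a zero in nonnegative integers.
\end{proof}

\section{Further Directions}

\begin{enumerate}
\item Can $\Esq(\rho)$ be approximated to any given precision by an algorithm? A search over extensions gives upper bounds converging to it. Fawzi and Fawzi \cite{FF22} construct semidefinite lower bounds and ask whether they converge. Our states give no obstruction to this. One would like a version of Theorem \ref{thm:rigid} for an algebra with traces that are not Connes embeddable.

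\item What are the smallest dimensions in which Theorems \ref{thm:attain} and \ref{thm:formula} hold? In particular, does every two-qubit state have an optimal extension on a separable Hilbert space?

\item Given a single state with algebraic entries, is it decidable whether it has an optimal extension? For the states $\rho_z$ it is, since one only has to test whether $z$ is a root of unity.
\end{enumerate}

\end{document}
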